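\documentclass[10pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathscr{T}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\pr}{pr}
\newcommand{\pair}[1]{\langle #1 \rangle}
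\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title[Adding points on the Riemann sphere]{Adding points to configurations on the Riemann sphere: the case of five points and the classification of sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that one can continuously add $m$ points to a configuration of five points on the sphere if and only if $60$ divides $m$. This settles the case left open by Chen and Salter. For every $n \ge 5$, we show that any rule for adding points to $n$ points can be deformed so that the new points cluster around the old ones, and we classify such rules up to homotopy in terms of homomorphisms of braid groups. These results come from a theorem about all surfaces of Euler characteristic at most $-3$: every splitting of the Birman exact sequence over a finite-index subgroup places the new point next to a puncture. In particular, the Birman exact sequence of the closed surface of genus $3$ does not virtually split.
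\end{abstract}

\maketitle

\section{Introduction}
Let $\Conf_n(S^2)$ be the space of $n$-element subsets of the sphere, and let $\Conf_{n,m}(S^2)$ be the space of pairs of disjoint subsets of sizes $n$ and $m$. Forgetting the second subset defines a fiber bundle
\[
P: \Conf_{n,m}(S^2) \to \Conf_n(S^2).
\]
A section of $P$ is a continuous rule that attaches $m$ \emph{new} points to each configuration of $n$ \emph{old} points. This paper determines when such a rule exists and describes the rules up to homotopy through sections.

The existence problem was raised by Gon\c calves--Guaschi \cite{GG}, who found congruence obstructions. Chen--Salter \cite{CS} constructed sections and strengthened the obstructions. Their combined results are as follows (for small $m$ in the case $n=4$, see Remark \ref{remark:four}).

\begin{theorem}[Gon\c calves--Guaschi, Chen--Salter]\label{theorem:known}
For $n = 3$, the bundle $P$ has a section if and only if $m \equiv 0,2 \pmod 3$; for $n = 4$, if and only if $m \equiv 0,6,16,22 \pmod{24}$; and for $n \ge 6$, if and only if $n(n-1)(n-2)$ divides $m$. For $n = 5$, there is a section if $60$ divides $m$, and there is none unless $m \equiv 0,12,45,57 \pmod{60}$.
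\end{theorem}

Our first theorem rules out the three undecided residues, and so completes the solution of the existence problem for all $n \ge 3$. The proof treats all $n \ge 5$ at once.

\begin{maintheorem}\label{theorem:existence}
For $n \ge 5$, the bundle $P$ has a section if and only if $n(n-1)(n-2)$ divides $m$. In particular, $m$ points can be added continuously to five points if and only if $60$ divides $m$.
\end{maintheorem}

The sections of \cite{CS} for $n \ge 5$ are \emph{cablings}: a ring of new points is placed around each old point. Chen--Salter ask whether every section is homotopic to one that they construct \cite[Question 1.2]{CS}. To answer this, let $B_{1,k} \le B_{k+1}$ be the group of braids in the disk whose permutation fixes one distinguished strand, and let $\Delta^2$ denote the full twist in any braid group. Call a homomorphism $\rho: B_{n-1} \to B_{1,k}$ \emph{admissible} if $\rho(\Delta^2) = \Delta^{-2}$.

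\begin{maintheorem}\label{theorem:classification}
Let $n \ge 5$ and $m \ge 1$. If $P$ has a section, then $m = nk$ for an integer $k$, and every section is homotopic to one that places $k$ new points in a small disk around each old point. Homotopy classes of sections of $\Conf_{n,nk}(S^2) \to \Conf_n(S^2)$ are in bijection with $B_{1,k}$-conjugacy classes of admissible homomorphisms $B_{n-1} \to B_{1,k}$.
\end{maintheorem}

Thus every section is a cabling in a generalized sense. The cablings of \cite{CS} correspond to homomorphisms with cyclic image. For each $n \ge 5$ there are admissible homomorphisms with nonabelian image (Example \ref{example:nonabelian}), so the question as posed has a negative answer. We do not list the admissible homomorphisms for general $k$. For the smallest possible $m$, the number of sections distinguishes $n=5$ from larger $n$.

\begin{maintheorem}\label{theorem:minimal}
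Let $m = n(n-1)(n-2)$. If $n \ge 6$, then $P$ has exactly one homotopy class of sections. If $n = 5$, it has infinitely many.
\end{maintheorem}

The first assertion of Theorem \ref{theorem:minimal} uses a recent preprint of De Pool--Huxford--Minahan--Schillewaert \cite{DHMS}. Nothing else in the paper depends on it.

We prove Theorems \ref{theorem:existence} and \ref{theorem:classification} by following one new point at a time, which requires passing to a finite cover of the base. The resulting problem makes sense for any connected oriented surface $\Sigma$ of finite type with $\chi(\Sigma)<0$. Consider the Birman exact sequence
\begin{equation}\label{equation:birman}
1 \to \pi_1(\Sigma,y) \to \PMod(\Sigma,y) \to \PMod(\Sigma) \to 1
\end{equation}
of pure mapping class groups. A \emph{virtual splitting} is a splitting $s: H \to \PMod(\Sigma,y)$ over a finite-index subgroup $H \le \PMod(\Sigma)$. It is \emph{peripheral} if $s(H)$ fixes the isotopy class of a curve that bounds a disk containing $y$ and exactly one puncture of $\Sigma$.

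\begin{maintheorem}\label{theorem:virtual}
If $\chi(\Sigma) \le -3$, then every virtual splitting of \eqref{equation:birman} is peripheral. In particular, there is no virtual splitting when $\Sigma$ is closed of genus $g \ge 3$.
\end{maintheorem}

The bound on $\chi$ is optimal (Remark \ref{remark:sharp}). For punctured spheres and $H = \PMod(\Sigma)$, the statement is due to L. Chen \cite{chen}. For closed surfaces of genus $g \ge 4$ it is due to Chen--Salter \cite{CS2}, whose theorem also covers finite-index subgroups of the Torelli group, which we do not treat. To our knowledge the closed case $g = 3$ is new; it says that the universal curve of genus $3$ has no continuous multisection. Theorem \ref{theorem:virtual} is a topological counterpart of the theorems of Hubbard \cite{hubbard} and Earle--Kra \cite{EK} on holomorphic sections of Teichm\"uller curves. It leaves the following open.

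\begin{question}
For the twice-punctured torus and the closed surface of genus $2$, does every non-peripheral virtual splitting come from a fixed point of the hyperelliptic involution?
\end{question}

The argument of \cite{CS} rests on torsion elements and on commutation relations among half-twists, some of which are missing when $n=5$. In a finite-index subgroup the torsion may disappear as well. Our substitute is Hodge theory. A virtual splitting gives cohomology classes on a finite cover of $\M_{0,n}$ that satisfy Arnold's relations \cite{arnold}. As in the Castelnuovo--de Franchis theorem and its extensions by Catanese \cite{catanese} and Arapura \cite{arapura}, vanishing cup products become pointwise relations among holomorphic forms. We read these relations as saying that certain lines over the function field meet in pairs. For $n \ge 5$ the lines cannot be coplanar, so they have a common point. Unless the splitting is degenerate, this point gives a holomorphic section, which Earle--Kra forbid. The degenerate case is handled by actions on trees.

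\para{Contents of the paper} Section \ref{section:mcg} collects background on mapping class groups. Sections \ref{section:hodge} and \ref{section:genus0} prove Theorem \ref{theorem:virtual} in genus zero. From this, Section \ref{section:cabling} deduces Theorems \ref{theorem:existence} and \ref{theorem:classification}. Section \ref{section:examples} gives examples and proves Theorem \ref{theorem:minimal}. Section \ref{section:genus} completes the proof of Theorem \ref{theorem:virtual} by induction on the genus.

\section{Mapping class groups}\label{section:mcg}
This section fixes notation and records the facts about surfaces that we need.

\subsection{Conventions}
We give $\Sigma$ a complete hyperbolic metric of finite area and treat marked points as punctures. A \emph{curve} is an isotopy class of simple closed curves. It is \emph{essential} if it does not bound a disk with at most one puncture. A \emph{multicurve} is a set of distinct, pairwise disjoint essential curves, which we realize by geodesics. A nontrivial element of $\pi_1(\Sigma)$ is \emph{peripheral} if it is freely homotopic into a neighborhood of a puncture, and \emph{hyperbolic} otherwise. For a finite set $X \subset S^2$ we write $S_X = S^2 \setminus X$ and $\PMod(X) = \PMod(S_X)$.

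The conjugation action of $\PMod(\Sigma,y)$ on the kernel of \eqref{equation:birman} is its natural action on $\pi_1(\Sigma,y)$. A \emph{$y$-curve} is a curve in $\Sigma \setminus \{y\}$ bounding a disk that contains $y$ and exactly one puncture of $\Sigma$. These are the essential curves that become inessential when $y$ is forgotten. The Dehn twist about a $y$-curve generates a maximal peripheral subgroup of $\pi_1(\Sigma,y)$, and this gives an equivariant bijection between $y$-curves and such subgroups. A mapping class that normalizes a peripheral subgroup fixes the corresponding $y$-curve, and so centralizes the subgroup.

\subsection{Nielsen--Thurston theory}
We use the following standard facts; see \cite{FM, ivanov}. The multicurve $C$ is allowed to be empty.
\begin{itemize}
\item[(F1)] Choose some components of $\Sigma \setminus C$, none a pair of pants. Every finite-index subgroup of $\PMod(\Sigma)$ contains an element that is supported on these components and is pseudo-Anosov on each of them.
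\item[(F2)] If $f$ preserves a component $W$ of $\Sigma \setminus C$ and is pseudo-Anosov on $W$, then a closed geodesic, simple or not, whose homotopy class has finite $f$-orbit is disjoint from $W$.
\item[(F3)] An infinite subgroup of $\PMod(\Sigma)$ either contains a pseudo-Anosov element or has a finite orbit on the set of essential curves.
\item[(F4)] The centralizer of a pseudo-Anosov element is virtually cyclic. Any other element of infinite order has a nonempty canonical reduction system, which is a multicurve preserved by its centralizer.
\item[(F5)] The kernel of \eqref{equation:birman} contains pseudo-Anosov elements \cite{kra}.
\end{itemize}

For the next two lemmas, assume that $\Sigma$ is not a pair of pants. We call a subgroup of $\PMod(\Sigma)$ \emph{reducible} if it has a finite orbit on the set of essential curves. By (F1) and (F2), a finite-index subgroup is not reducible. By (F2) and (F3), a subgroup with a finite orbit on the set of hyperbolic conjugacy classes is reducible.

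\begin{lemma}\label{lemma:twocusps}
If $G \le \PMod(\Sigma,y)$ fixes two distinct $y$-curves, then its image in $\PMod(\Sigma)$ is reducible. Consequently, at most one $y$-curve has finite orbit under a virtual splitting, and a virtual splitting is peripheral if its restriction to a finite-index subgroup is.
\end{lemma}
\begin{proof}
The group $G$ centralizes two distinct maximal peripheral subgroups. These generate a nonelementary Fuchsian group, which contains a hyperbolic element. This proves the first statement, and the rest follows because finite-index subgroups are not reducible.
\end{proof}

The second lemma is a version of an observation of Scott--Swarup \cite{SS}.

\begin{lemma}\label{lemma:invariant}
Let $L \le \pi_1(\Sigma,y)$ be nontrivial, finitely generated and of infinite index, and let $G \le \PMod(\Sigma,y)$ normalize $L$. Then either $L$ is cyclic and peripheral, or the image of $G$ in $\PMod(\Sigma)$ is reducible.
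\end{lemma}
\begin{proof}
This is clear if $L$ is cyclic. Otherwise $L$ is a finitely generated nonelementary Fuchsian group of infinite covolume. The complement of its limit set then consists of a finite, nonzero number of $L$-orbits of intervals, and the stabilizer in $L$ of each interval is generated by a hyperbolic element. The group $G$ acts on the circle at infinity and permutes these intervals. It therefore preserves a finite nonempty set of hyperbolic conjugacy classes.
\end{proof}

\subsection{Trees}\label{subsection:trees}
For a nonempty multicurve $C \subset \Sigma$, let $\T_C$ be the tree dual to the preimage of $C$ in the universal cover. Each vertex lies over a component of $\Sigma \setminus C$, and its stabilizer in $\pi_1(\Sigma,y)$ is a conjugate of the fundamental group of that component. A nontrivial element of $\pi_1(\Sigma,y)$ fixes at most one edge, and a peripheral element fixes no edge.

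The action on $\T_C$ extends to the elements of $\PMod(\Sigma,y)$ whose image in $\PMod(\Sigma)$ preserves $C$. As in Kent--Leininger--Schleimer \cite{KLS}, the vertices correspond equivariantly to the \emph{lifts} of $C$, that is, the multicurves in $\Sigma \setminus \{y\}$ that map bijectively to $C$ when $y$ is forgotten. The lift attached to a vertex is obtained by dragging $y$ into the corresponding region of the universal cover.

Suppose that a finitely generated group acts on a tree without inversions. If every element fixes a vertex, then the group fixes a vertex \cite{serre}. If the group fixes no vertex, then there is a unique minimal invariant subtree. This subtree is a union of axes and contains finitely many orbits of edges.

\section{Proof of Theorem \ref{theorem:virtual}: Hodge theory}\label{section:hodge}
In this section and the next, $X = \{x_1,\dots,x_n\} \subset S^2$ with $n \ge 5$, and $s: H \to \PMod(X \cup \{y\})$ is a virtual splitting. The goal of this section is the following weak form of Theorem \ref{theorem:virtual}.

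\begin{proposition}\label{proposition:hodge}
There is a three-element subset $X_0 \subset X$ such that the image of $s(H)$ in $\PMod(X_0 \cup \{y\}) \cong \pi_1(S_{X_0},y)$ has infinite index.
\end{proposition}

\subsection{Two inputs}
Normalize $(x_1,x_2,x_n) = (0,1,\infty)$. Then $x_3,\dots,x_{n-1}$ are coordinates on the moduli space $\M_{0,n}$, and $\M_{0,n+1}$ has one further coordinate $y$. These spaces are aspherical, with fundamental groups $\PMod(X)$ and $\PMod(X \cup \{y\})$. The first input is \cite[Section 4.6]{EK}; see also \cite{lin}.

\begin{theorem}[Earle--Kra]\label{theorem:EK}
For $n \ge 5$, the universal family of $n$-punctured spheres over Teichm\"uller space has no holomorphic section. That is, there is no holomorphic function $u$ on the universal cover of $\M_{0,n}$ such that $u - x_1, \dots, u - x_{n-1}$ are all nowhere zero.
\end{theorem}

The second input is Deligne's mixed Hodge theory \cite{deligne}; see also \cite[Chapters 3--5]{PS}. Let $V$ be a smooth connected quasi-projective variety, and fix a smooth compactification with normal crossing boundary. Holomorphic $k$-forms on $V$ with logarithmic poles along the boundary are closed, and taking cohomology classes identifies the space of these forms with $F^kH^k(V;\C)$. There is a bigrading $H^k(V;\C) = \bigoplus I^{p,q}$, compatible with cup products, in which $p \le k$ and $F^kH^k = \bigoplus_q I^{k,q}$. In degree one, $H^1 = I^{1,0} \oplus I^{0,1} \oplus I^{1,1}$ and $\overline{I^{0,1}} = I^{1,0}$.

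Let $\pr$ be the projection of $H^k(V;\C)$ to the logarithmic $k$-forms along the summands with $p<k$. The facts above have two consequences.
\begin{itemize}
\item[(H1)] For $a,b \in H^1(V;\C)$, there is an equality of forms $\pr(a \smile b) = \pr(a) \wedge \pr(b)$.
\item[(H2)] The map $\pr$ is injective on $H^1(V; 2\pi\sqrt{-1}\,\Z)$. Indeed, its kernel $I^{0,1}$ meets its own conjugate trivially.
\end{itemize}

\subsection{Proof of Proposition \ref{proposition:hodge}}
Suppose that the image has finite index for every $X_0$. Let $V \to \M_{0,n}$ be the finite cover corresponding to $H$; it is a smooth quasi-projective variety. Choose a continuous map $f: V \to \M_{0,n+1}$ inducing $s$. For distinct $i,j \in \{1,\dots,n-1\}$, set
\[
a_i = f^*[d\log(y-x_i)] \in H^1(V;2\pi\sqrt{-1}\,\Z), \qquad \alpha_i = \pr(a_i), \qquad \omega_{ij} = d\log(x_i-x_j).
\]
Here $\omega_{ij}$ is regarded as a logarithmic form on $V$. Since $s$ is a splitting, its class is the pullback under $f$ of the class of the same name on $\M_{0,n+1}$.

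\para{Step 1: The Arnold relations} The function $t_{ij} = (y-x_i)/(x_j-x_i)$ is the forgetful map $\M_{0,n+1} \to \M_{0,4} = \C \setminus \{0,1\}$ that remembers $x_i,x_j,x_n,y$. Under $t_{ij} \circ f$, the basis $[d\log t], [d\log(t-1)]$ of $H^1(\C \setminus\{0,1\};\C)$ pulls back to
\[
a_i - [\omega_{ij}], \qquad a_j - [\omega_{ij}].
\]
These two classes have zero cup product, because $H^2(\C \setminus \{0,1\};\C) = 0$. They are linearly independent, because $t_{ij} \circ f$ has finite-index image on $\pi_1$. By (H1) and (H2),
\begin{equation}\label{equation:arnold}
(\alpha_i - \omega_{ij}) \wedge (\alpha_j - \omega_{ij}) = 0, \qquad \alpha_i \ne \alpha_j, \qquad \alpha_j \ne \omega_{ij}.
\end{equation}

\para{Step 2: A configuration of lines} Let $\K$ be the function field of $V$, and let $\Omega$ be the $\K$-vector space of rational $1$-forms. It has basis $dx_3,\dots,dx_{n-1}$. In the affine space $\K \oplus \Omega$ over $\K$, consider the points and lines
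\[
p_i = (x_i, dx_i), \qquad \ell_i = p_i + \K\cdot(1,\alpha_i) \qquad (1 \le i \le n-1).
\]
We have $p_i - p_j = (x_i-x_j)(1,\omega_{ij})$. The first relation in \eqref{equation:arnold} says that the vectors $(1,\alpha_i)$, $(1,\alpha_j)$, $(1,\omega_{ij})$ are linearly dependent, so $\ell_i$ and $\ell_j$ are coplanar. The second says that they are not parallel. Hence any two of the lines meet in exactly one point.

Lines that meet in pairs either lie in one plane or pass through one point. Since $n \ge 5$, our lines contain the points
\[
p_1 = (0,0), \quad p_2 = (1,0), \quad p_3 = (x_3,dx_3), \quad p_4 = (x_4,dx_4),
\]
which are not coplanar. So the lines have a common point $(u,\xi) \in \K \oplus \Omega$.

If $u = x_i$ for some $i$, then this point is $p_i$. In that case $p_i \in \ell_j$ for $j \ne i$, so $\alpha_j = \omega_{ij}$, contrary to \eqref{equation:arnold}. Therefore $u \ne x_i$ for all $i$, and
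\begin{equation}\label{equation:alpha}
\alpha_i = \frac{\xi - dx_i}{u - x_i} = d\log(u-x_i) + \frac{\eta}{u-x_i}, \qquad \text{where } \eta = \xi - du.
\end{equation}

\para{Step 3: A holomorphic section} Since $\alpha_i$ is closed, \eqref{equation:alpha} gives
\[
(u-x_i)\,d\eta = (du - dx_i)\wedge \eta.
\]
Subtracting this from the same equation for $x_1 = 0$ yields $x_i\, d\eta = dx_i \wedge \eta$. For $i = 2$ this says that $d\eta = 0$. For $i = 3,4$ it then says that $dx_3 \wedge \eta = dx_4 \wedge \eta = 0$. Hence $\eta = 0$.

It follows that $d\log(u-x_i) = \alpha_i$ is holomorphic on $V$. The rational function $u - x_i$ therefore has no zero or pole along any divisor of the smooth variety $V$, so it is holomorphic and nowhere zero. This contradicts Theorem \ref{theorem:EK}. \qed

\section{Proof of Theorem \ref{theorem:virtual}: Genus zero}\label{section:genus0}
We first show that $s$ becomes peripheral after one old point is forgotten. We then restore that point by means of a fixed point theorem for trees.

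\subsection{Forgetting an old point}
Take $X_0$ as in Proposition \ref{proposition:hodge} and choose $x \in X \setminus X_0$. Put $X' = X \setminus \{x\}$, and let $\psi: H \to \PMod(X' \cup \{y\})$ be $s$ followed by forgetting $x$.

\begin{lemma}\label{lemma:forget}
A finite-index subgroup of $\psi(H)$ fixes a $y$-curve of $S_{X'}$.
\end{lemma}
\begin{proof}
Let $K = H \cap \pi_1(S_{X'},x)$ be the kernel of $H \to \PMod(X')$. It is a finitely generated nonabelian free group. The image of $\psi(H)$ in $\PMod(X')$ has finite index and $|X'| \ge 4$, so this image is not reducible.

The group $\psi(K)$ lies in $\pi_1(S_{X'},y)$ and is normalized by $\psi(H)$. It has infinite index there, since its image in the quotient $\pi_1(S_{X_0},y)$ has infinite index. If $\psi(K) \ne 1$, then Lemma \ref{lemma:invariant} shows that $\psi(K)$ is peripheral, and $\psi(H)$ fixes the corresponding $y$-curve.

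Suppose that $\psi(K) = 1$. Then $s(K)$ is a finitely generated noncyclic subgroup of $\pi_1(S_{X' \cup \{y\}},x)$, normalized by $s(H)$. It has infinite index, because it meets the infinite kernel of $\pi_1(S_{X' \cup \{y\}},x) \to \pi_1(S_{X'},x)$ trivially. By Lemma \ref{lemma:invariant}, applied with base point $x$, a finite-index subgroup of $\psi(H)$ fixes an essential curve of $S_{X' \cup \{y\}}$. This curve cannot remain essential in $S_{X'}$, so it is a $y$-curve.
\end{proof}

\subsection{Actions on trees}
The next lemma holds for any finite-index subgroup $H \le \PMod(X)$ with $|X| \ge 5$. It will be used again in Section \ref{section:cabling}.

\begin{lemma}\label{lemma:tree}
Suppose that $H$ acts on a tree without inversions and fixes no vertex. Then no edge of the minimal invariant subtree $\T_0$ has reducible stabilizer.
\end{lemma}
\begin{proof}
Suppose that the stabilizer $H_e$ of an edge $e$ of $\T_0$ has a finite-index subgroup fixing an essential curve $c$. One side of $c$ contains at least three points of $X$; let $z$ be one of them. Then $c$ is still essential after $z$ is forgotten. Let $K_z$ be the kernel of $H \to \PMod(X \setminus \{z\})$, a finitely generated normal subgroup of $H$.

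If $K_z$ fixes a vertex, then its fixed set is an $H$-invariant subtree, and so contains $\T_0$. This gives $K_z \le H_e$, which is impossible because $K_z$ contains a pseudo-Anosov element by (F5).

So $K_z$ has a unique minimal invariant subtree. By normality this subtree is $H$-invariant, so it equals $\T_0$. Thus $K_z$ has finitely many orbits of edges in $\T_0$, and $K_zH_e$ has finite index in $H$. The image of $H_e$ in $\PMod(X \setminus \{z\})$ then has finite index. But this image is reducible, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:virtual} in genus zero]
Here $\chi(\Sigma) \le -3$ means that $n \ge 5$. By Lemmas \ref{lemma:twocusps} and \ref{lemma:forget}, we may assume that $\psi(H)$ fixes a curve $\gamma \subset S_{X' \cup \{y\}}$ enclosing $y$ and one point $x' \in X'$. Through $s$, the group $H$ acts on the tree $\T_\gamma$ of the surface $S_{X' \cup \{y\}}$ with base point $x$.

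The vertices of $\T_\gamma$ are the lifts of $\gamma$ to $S_{X \cup \{y\}}$. They are of two types: those enclosing exactly $\{y,x'\}$, and those enclosing exactly $\{y,x',x\}$. The action preserves types, and every edge joins vertices of different types. When $y$ is forgotten, a curve of the second type becomes an essential curve of $S_X$. So the stabilizer in $H$ of a vertex of the second type is reducible, and hence so is every edge stabilizer.

By Lemma \ref{lemma:tree}, $H$ fixes a vertex. As $H$ is not reducible, this vertex is of the first type. It is a $y$-curve of $S_X$ fixed by $s(H)$.
\end{proof}

\section{Every section is a cabling}\label{section:cabling}
This section proves Theorems \ref{theorem:existence} and \ref{theorem:classification}. Let $X$ be the set of old points and $Y$ the set of new points. Let $\Mod_n$ be the mapping class group of $(S^2,X)$, and let $\Mod_{n,m}$ be the group of mapping classes that preserve each of $X$ and $Y$.

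\subsection{From sections to splittings}
The following translation is standard; compare \cite{GG} and \cite[Section 2]{CS}.

\begin{lemma}\label{lemma:translate}
For $n \ge 3$, homotopy classes of sections of $P$ are in bijection with splittings of $\Mod_{n,m} \to \Mod_n$ up to conjugation by the kernel.
\end{lemma}
\begin{proof}
The fiber $\Conf_m(S_X)$ is aspherical. The base is finitely covered by $\PGL_2(\C) \times \M_{0,n}$, so its second homotopy group vanishes. By obstruction theory, homotopy classes of sections correspond to splittings of $P_*$ on fundamental groups, up to conjugation by the kernel.

These fundamental groups are central extensions of $\Mod_{n,m}$ and $\Mod_n$ by $\Z/2\Z$. In each, the central $\Z/2\Z$ is generated by the full twist, which is the only element of order two \cite[Section 2]{CS}. So a splitting of $P_*$ preserves the full twist and descends to the mapping class groups. Conversely, $P_*$ takes the full twist to the full twist, so the first extension is the pullback of the second, and a splitting of mapping class groups lifts uniquely.
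\end{proof}

\subsection{Invariant disks}
Theorem \ref{theorem:virtual} puts each new point next to an old point once the other new points are forgotten. We must show that this can be done for all new points simultaneously.

\begin{definition}
A \emph{disk system} is a collection of disjoint closed disks $D_1,\dots,D_n \subset S^2$ whose interiors cover $X \cup Y$, with $x_i \in D_i$. It is considered up to isotopy relative to $X \cup Y$. Its \emph{main component} is the complement of the disks, which we identify with $S_X$.
\end{definition}

\begin{proposition}\label{proposition:disks}
Let $n \ge 5$, let $H \le \PMod(X)$ have finite index, and let $s: H \to \PMod(X \cup Y)$ be a splitting of the forgetful map over $H$. Then $s(H)$ preserves exactly one disk system.
\end{proposition}
\begin{proof}
We prove existence by induction on $|Y|$. The case $|Y| = 1$ is Theorem \ref{theorem:virtual} in genus zero. Let $Y = Y' \cup \{y\}$ with $Y'$ nonempty. After $y$ is forgotten there is an invariant disk system $D_1',\dots,D_n'$ for $Y'$. Let $C$ consist of those $\partial D_i'$ that are essential in $\Sigma = S_{X \cup Y'}$. Then $H$ acts through $s$ on $\T_C$. Call a vertex \emph{main} if it lies over the main component. Every edge has exactly one main endpoint, so there are no inversions.

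We claim that $H$ fixes a vertex. Forgetting $Y'$ gives a virtual splitting $\bar s: H \to \PMod(X \cup \{y\})$ and an equivariant homomorphism $\theta: \pi_1(\Sigma,y) \to \pi_1(S_X,y)$. By Theorem \ref{theorem:virtual}, $\bar s(H)$ centralizes a maximal peripheral subgroup $Z \le \pi_1(S_X,y)$. For an edge $e$, the image under $\theta$ of the stabilizer of $e$ in $\pi_1(\Sigma,y)$ is a maximal peripheral subgroup $Z_e$, and $\bar s(H_e)$ normalizes $Z_e$. By Lemma \ref{lemma:twocusps}, $H_e$ is reducible whenever $Z_e \ne Z$.

Now $\theta$ is injective on the stabilizer of a main vertex, so distinct edges at a main vertex have distinct groups $Z_e$. If $H$ fixed no vertex, then its minimal subtree would contain a line, and hence two edges at some main vertex. One of these would have $Z_e \ne Z$, contradicting Lemma \ref{lemma:tree}. This proves the claim.

So $s(H)$ preserves a lift of $C$. If $y$ lies in one of the disks bounded by this lift, we have an invariant disk system. Otherwise $y$ lies in the main component, and restriction to that component is a virtual splitting for $S_X$. By Theorem \ref{theorem:virtual}, $s(H)$ fixes a curve there that encloses $y$ and exactly one of the disks $D_i'$. Replacing $D_i'$ by the larger disk that this curve bounds completes the induction.

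For uniqueness, suppose that there are two invariant systems. Realize their essential boundary curves by geodesics, and let $M$ and $M'$ be the main components. If $h \in H$ is pseudo-Anosov, then $s(h)$ is pseudo-Anosov on $M$. By (F2), $\partial M'$ is disjoint from $M$. Since $M$ contains curves that are essential in $S_X$, it does not lie in one of the disks of the second system. Hence $M \subset M'$, and by symmetry $M = M'$.
\end{proof}

\subsection{Splittings that preserve a disk system}
Let $n \ge 3$ and $m = nk$ with $k \ge 1$. Fix a disk system with $k$ new points in each disk, and let $E \le \Mod_{n,m}$ be its stabilizer. There is an exact sequence
\[
1 \to A \to E \xrightarrow{\ q\ } \Mod_n \to 1, \qquad A = A_1 \times \dots \times A_n,
\]
where $A_i \cong B_{1,k}$ consists of the classes supported in $D_i$ (see \cite[Section 3.6]{FM}). The first half of the next proof is the nonabelian Shapiro lemma; compare \cite{stix}.

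\begin{lemma}\label{lemma:shapiro}
The $A$-conjugacy classes of splittings of $q$ are in bijection with the $B_{1,k}$-conjugacy classes of admissible homomorphisms $B_{n-1} \to B_{1,k}$.
\end{lemma}
\begin{proof}
Let $G \le \Mod_n$ be the stabilizer of $x_n$. Put $E' = q^{-1}(G)$ and $\bar E = E'/(A_1 \times \dots \times A_{n-1})$, so that $\bar E$ is an extension of $G$ by $A_n$.

By taking point stabilizers, $A$-conjugacy classes of splittings of $q$ correspond to isomorphism classes of $E$-sets on which $A$ acts simply transitively. The same holds for $\bar E$ and $A_n$. Given such an $E$-set $\Lambda$, let $\Lambda_i$ be its quotient by $\prod_{j \ne i} A_j$. Then $\Lambda_n$ is an $\bar E$-set on which $A_n$ acts simply transitively, and there are isomorphisms of $E$-sets
\[
\textstyle \bigsqcup_i \Lambda_i \cong E \times_{E'} \Lambda_n, \qquad \Lambda \cong \prod_i \Lambda_i.
\]
Conversely, given such an $\bar E$-set $\Lambda_n$, the product of the $n$ fibers of $E \times_{E'} \Lambda_n \to E/E'$ is an $E$-set on which $A$ acts simply transitively. These constructions are inverse to each other. So it suffices to classify the splittings of $\bar E \to G$ up to conjugation by $A_n$.

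Forgetting the new points outside $D_n$ identifies $\bar E$ with the stabilizer of $\partial D_n$ and $x_n$ in the mapping class group of the remaining marked sphere. The two sides of $\partial D_n$ are disks with mapping class groups $B_{n-1}$ and $B_{1,k}$, and in both the full twist is the Dehn twist about $\partial D_n$. Thus
\[
\bar E = (B_{n-1} \times B_{1,k})/\pair{(\Delta^2,\Delta^{-2})}, \qquad G = B_{n-1}/\pair{\Delta^2}.
\]
A splitting sends the class of $b \in B_{n-1}$ to the class of $(b,\rho(b))$ for a unique homomorphism $\rho: B_{n-1} \to B_{1,k}$. A homomorphism $\rho$ arises in this way exactly when $\rho(\Delta^2) = \Delta^{-2}$. Conjugating the splitting by $A_n$ conjugates $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:classification}]
We use Lemma \ref{lemma:translate}. Let $s: \Mod_n \to \Mod_{n,m}$ be a splitting, and let $H = s^{-1}(\PMod(X \cup Y))$. This is a normal subgroup of finite index. By Proposition \ref{proposition:disks}, $s(H)$ preserves a unique disk system, which must then be preserved by $s(\Mod_n)$. The disks are permuted transitively, so each contains the same number $k$ of new points, and $m = nk$.

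Any two disk systems with $k$ new points in each disk differ by an element of the kernel of $\Mod_{n,m} \to \Mod_n$, since both are regular neighborhoods of $X$. So $s$ is conjugate by this kernel to a splitting with values in $E$. If two splittings with values in $E$ are conjugate by an element of the kernel, then that element preserves the disk system by uniqueness, and so lies in $A$. The bijection now follows from Lemma \ref{lemma:shapiro}.

Finally, the configurations having $k$ new points in a small round disk about each old point form a subbundle of $P$. Its fiber $\prod_i \Conf_k(D_i \setminus \{x_i\})$ is aspherical with fundamental group $A$. The proof of Lemma \ref{lemma:translate}, with $E$ in place of $\Mod_{n,m}$, shows that every splitting of $q$ comes from a section of this subbundle.
\end{proof}

\subsection{Divisibility}
From now on put $N = (n-1)(n-2)$. Let $\phi_k \in B_{1,k}$ be the braid that rotates a ring of $k$ equally spaced points through the angle $2\pi/k$ about the distinguished strand, so that $\phi_k^k = \Delta^2$.

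\begin{lemma}\label{lemma:divisible}
An admissible homomorphism $B_{n-1} \to B_{1,k}$ exists if and only if $N$ divides $k$.
\end{lemma}
\begin{proof}
Let $\lambda: B_{1,k} \to \Z$ be the total winding number of the $k$ ordinary strands about the distinguished one. Then $\lambda(\Delta^2) = k$. In $B_{n-1}$, the full twist is a product of $N$ standard generators $\sigma_i$, and these are all conjugate. If $\rho$ is admissible, it follows that $-k = N\lambda(\rho(\sigma_1))$. Conversely, if $N$ divides $k$, then $\rho(\sigma_i) = \phi_k^{-k/N}$ defines an admissible homomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:existence}]
The case $m=0$ is trivial. For $m \ge 1$, combine Theorem \ref{theorem:classification} and Lemma \ref{lemma:divisible}.
\end{proof}

\section{Examples and the minimal case}\label{section:examples}
In the cabling construction of \cite[Section 3]{CS}, only powers of a single braid are inserted along the strands. The associated homomorphism $\rho$ therefore has cyclic image. We now produce sections that are not of this form and prove Theorem \ref{theorem:minimal}.

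\begin{example}\label{example:nonabelian}
For $Q \in \Conf_{n-1}(\C)$, let $\delta(Q)$ be the product of $z - z'$ over the $N$ ordered pairs of distinct points of $Q$. Set
\[
\varepsilon(Q) = \frac{|\delta(Q)|^{1/N}}{N \max_{z \in Q}|z|}, \qquad
\Phi(Q) = \left\{\, \overline{w + \varepsilon(Q) z} \ :\ w^N = \delta(Q),\ z \in Q \,\right\}.
\]
The set $\Phi(Q)$ consists of $N$ disjoint small mirror images of $Q$, none containing $0$. So $\Phi$ is a continuous map to $\Conf_k(\C^*)$ with $k = N(n-1)$, and it induces $\rho: B_{n-1} \to B_{1,k}$. Since $\Phi(\zeta Q) = \zeta^{-1}\Phi(Q)$ for $|\zeta| = 1$, this homomorphism is admissible. The permutation action on the pairs $(w,z)$ covers the action on $Q$, so the image of $\rho$ surjects onto the symmetric group $S_{n-1}$. For $n \ge 5$, the corresponding section adds $n(n-1)^2(n-2)$ points and is not homotopic to a cabling from \cite{CS}.
\end{example}

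We will use the following result \cite[Theorem B]{DHMS}. A homomorphism to a braid group is \emph{irreducible} if its image preserves no nonempty multicurve in the punctured disk.

\begin{theorem}[De Pool--Huxford--Minahan--Schillewaert]\label{theorem:DHMS}
If $r \ge 5$, $r' \ge 3$ and $r' \ne r$, then every irreducible homomorphism $B_r \to B_{r'}$ has cyclic image.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{theorem:minimal}]
By Theorem \ref{theorem:classification}, we must count conjugacy classes of admissible homomorphisms $\rho: B_{n-1} \to B_{1,N}$. Write $\phi = \phi_N$.

Let $n \ge 6$, and suppose that the image of $\rho$ preserves a nonempty multicurve. If some of its curves enclose the distinguished puncture, then these are nested and so each is invariant; forget the punctures outside one of them. If none does, collapse the disk bounded by each outermost curve to a puncture. In either case the full twist goes to the full twist, and we obtain an admissible homomorphism to $B_{1,k}$ with $1 \le k < N$. This contradicts Lemma \ref{lemma:divisible}.

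So $\rho$ is irreducible, and by Theorem \ref{theorem:DHMS} it sends every $\sigma_i$ to the same braid $\beta$. We have $\beta^N = \Delta^{-2} = \phi^{-N}$. Roots of a braid are unique up to conjugacy \cite{GM}, so $\beta$ is conjugate to $\phi^{-1}$ in $B_{N+1}$. The conjugating element lies in $B_{1,N}$, since the distinguished strand is the only one fixed by $\phi$. Thus there is exactly one class.

Let $n = 5$, so that $N = 12$. Write $B_3 = \pair{a,b \mid a^2 = b^3}$ with $a = \sigma_1\sigma_2\sigma_1$ and $b = \sigma_1\sigma_2$. The surjection $B_4 \to B_3$ that identifies $\sigma_3$ with $\sigma_1$ sends the full twist to $a^4$. Let $\tau \in B_{1,12}$ be the Dehn twist about a small curve enclosing two adjacent points of the ring. Then $h = \tau\phi^6\tau\phi^{-6}$ is a pure braid that commutes with $\phi^6$. For each $j \in \Z$, the assignment
\[
a \mapsto \phi^{-3}, \qquad b \mapsto h^j\phi^{-2}h^{-j}
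\]
therefore defines a homomorphism on $B_3$, and its composite $\rho_j$ with $B_4 \to B_3$ is admissible.

Let $t$ denote conjugation by $\phi^{-1}$ on the abelianization of the pure braid group. The image of $aba^{-1}b^{-1}$ is a pure braid whose class there is
\[
-j\,(t^3-1)(t^2-1)(1+t^6)[\tau].
\]
The classes $[\tau], t[\tau],\dots,t^{11}[\tau]$ are linearly independent, so the linking numbers of this braid are unbounded as $j$ varies. Conjugation only permutes linking numbers. Hence the $\rho_j$ lie in infinitely many conjugacy classes.
\end{proof}

\begin{remark}\label{remark:four}
The arXiv version of \cite{CS} states the existence result for $n = 4$ only for $m \ge 70$, but its constructions give the smaller values too. On the elliptic curve branched over the four old points, the $4$-torsion and the $6$-torsion project to $6$ and $16$ new points respectively. These two sets are disjoint, since a point that is both $4$-torsion and $6$-torsion is $2$-torsion. This gives sections with $m = 0,6,16,22$. Any multiple of $24$ further points can be added by cabling in sufficiently small disks.
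\end{remark}

\section{Proof of Theorem \ref{theorem:virtual}: Positive genus}\label{section:genus}
Cutting along a nonseparating curve lowers the genus and preserves the Euler characteristic, so we can argue by induction on the genus. Let $\Sigma$ have genus $g \ge 1$ and $\chi(\Sigma) \le -3$, and assume Theorem \ref{theorem:virtual} in genus $g-1$. Let $s: H \to \PMod(\Sigma,y)$ be a virtual splitting, and write $\pi = \pi_1(\Sigma,y)$.

For a nonseparating curve $c$, let $H_c \le H$ be its stabilizer, and let $Z_c \le \pi$ be the subgroup of elements with finite orbit under $s(H_c)$. We will show that $Z_c$ is peripheral and independent of $c$. The tool for comparing these groups is the following.

\begin{lemma}\label{lemma:periodic}
Let $C$ be a nonempty multicurve. Suppose that the image of $f \in \PMod(\Sigma,y)$ in $\PMod(\Sigma)$ is supported on a component $W$ of $\Sigma \setminus C$ and is pseudo-Anosov on $W$, and that every curve of $C$ borders $W$. Let $Z \le \pi$ be a finitely generated noncyclic subgroup whose elements have finite $f$-orbits. Then $Z$ is conjugate into the fundamental group of a component of $\Sigma \setminus C$ other than $W$.
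\end{lemma}
\begin{proof}
By (F2), the geodesic of a hyperbolic element of $Z$ misses $W$, and so does not cross $C$. Thus every element of $Z$ fixes a vertex of $\T_C$, and hence $Z$ fixes a vertex. Suppose that this vertex lies over $W$. Then the axis of each hyperbolic element of $Z$ lies in the closure of the corresponding region but misses its interior, so it lies in the preimage of $C$. No two such axes cross. But a nonelementary Fuchsian group contains hyperbolic elements with crossing axes, since pairs of endpoints of axes are dense among pairs of limit points.
\end{proof}

The first step of the next proof, the use of canonical reduction systems to lift a curve, follows \cite{CS2}.

\begin{lemma}\label{lemma:Zc}
The group $Z_c$ is a maximal cyclic subgroup of $\pi$. It is either peripheral or generated by an element representing $c$.
\end{lemma}
\begin{proof}
We first show that $Z_c \ne 1$. Let $T_c$ be the Dehn twist about $c$, and choose $r \ge 1$ with $T_c^r \in H$. The element $s(T_c^r)$ has infinite order and is central in $s(H_c)$, which is not virtually cyclic. By (F4), there is a finite-index subgroup $H' \le H_c$ such that $s(H')$ fixes an oriented essential curve $c'$ in $\Sigma \setminus \{y\}$. By (F1) and (F2), forgetting $y$ makes $c'$ either inessential or equal to $c$. In the first case $c'$ is a $y$-curve, and $Z_c \ne 1$.

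In the second case, let $\Sigma' = \Sigma \setminus c'$. Cutting along $c'$ gives a homomorphism $s': H' \to \PMod(\Sigma',y)$. Its composite with the map to $\PMod(\Sigma')$ has finite-index image, and has central kernel $H' \cap \pair{T_c}$. If $s'$ is nontrivial on this kernel, then it sends the kernel to a nontrivial subgroup of $\pi_1(\Sigma',y)$ centralized by $s'(H')$. If $s'$ is trivial on this kernel, then it descends to a virtual splitting for $\Sigma'$, which is peripheral by induction. Either way, $s'(H')$ centralizes a nontrivial element of $\pi_1(\Sigma',y)$. As this group embeds equivariantly in $\pi$, we get $Z_c \ne 1$.

Now take $h \in H_c$ pseudo-Anosov on $\Sigma \setminus c$. By Lemma \ref{lemma:periodic} with $f = s(h)$, any two elements of $Z_c$ generate a cyclic group. So $Z_c$ is abelian, hence cyclic. It is maximal cyclic because roots in $\pi$ are unique. The last assertion follows from (F2).
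\end{proof}

\begin{lemma}\label{lemma:peripheral}
The group $Z_c$ is peripheral.
\end{lemma}
\begin{proof}
Suppose not. By Lemma \ref{lemma:Zc}, $Z_c \ne Z_d$ for every nonseparating curve $d \ne c$, so $\pair{Z_c,Z_d}$ is noncyclic. Its elements have finite orbits under $s(H_c \cap H_d)$.

If $g \ge 2$, choose $d$ disjoint from $c$ with $\Sigma \setminus (c \cup d)$ connected. Then (F1) and Lemma \ref{lemma:periodic}, with $C = \{c,d\}$, give a contradiction.

If $g = 1$, then $\Sigma$ has at least three punctures. Choose disjoint nonseparating curves $d,e$ so that $c,d,e$ cut $\Sigma$ into three annuli $R_{cd}, R_{de}, R_{ce}$, each containing a puncture. The component of $\Sigma \setminus (c \cup d)$ other than $R_{cd}$ is not a pair of pants. By (F1) and Lemma \ref{lemma:periodic}, $\pair{Z_c,Z_d}$ is conjugate into $\pi_1(R_{cd})$, so it fixes a vertex $v_{cd}$ of $\T_{\{c,d,e\}}$ lying over $R_{cd}$. In the same way, $\pair{Z_c,Z_e}$ fixes a vertex $v_{ce}$ over $R_{ce}$.

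If $Z_d = Z_e$, then this group fixes two vertices and so is not peripheral. Its generator would then represent both $d$ and $e$, which is absurd. So $\pair{Z_d,Z_e}$ is also noncyclic, and it fixes a vertex $v_{de}$ over $R_{de}$. The three vertices are distinct. Any two of them are fixed by a common nontrivial element of $\pi$, and such an element fixes at most one edge, so they are adjacent. This is a triangle in a tree, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:virtual}]
Let $c$ and $d$ be curves that cross exactly once. A neighborhood of $c \cup d$ is a one-holed torus, and its complement $W$ is connected with $\chi(W) \le -2$. By (F1), some $h \in H_c \cap H_d$ is supported on $W$ and pseudo-Anosov there. If $Z_c \ne Z_d$, then Lemma \ref{lemma:periodic} conjugates $\pair{Z_c,Z_d}$ into the fundamental group of the one-holed torus. That group contains no peripheral element of $\pi$, contrary to Lemma \ref{lemma:peripheral}. Hence $Z_c = Z_d$.

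Any two nonseparating curves are joined by a sequence of curves in which consecutive terms cross exactly once \cite[Section 4.1]{FM}. So $Z = Z_c$ does not depend on $c$. For $h \in H$ we have $s(h)Z_cs(h)^{-1} = Z_{h(c)}$. Thus $s(H)$ normalizes the peripheral subgroup $Z$ and fixes the corresponding $y$-curve.
\end{proof}

\begin{remark}\label{remark:sharp}
Apart from the pair of pants, the surfaces with $-2 \le \chi < 0$ are the four-punctured sphere, the once- and twice-punctured tori, and the closed surface of genus $2$. Theorem \ref{theorem:virtual} fails for all four. Each has a hyperelliptic involution $\iota$, commuting with $\PMod(\Sigma)$, with a fixed point $y \in \Sigma$. Following this fixed point over a finite cover of moduli space gives a virtual splitting that commutes with $\iota$. If it were peripheral, then $\iota$ would fix its unique invariant $y$-curve. But $\iota$ acts on the universal cover as a rotation about a lift of $y$, and so fixes no cusp.
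\end{remark}

\end{document}
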